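\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\F}{\mathbf{F}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mE}{\mathcal{E}}
\newcommand{\mR}{\mathcal{R}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\ov}{\overline}
\newcommand{\bmat}{\left[\begin{matrix}}
\newcommand{\emat}{\end{matrix}\right]}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Sym}{Sym}

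\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}
\numberwithin{equation}{section}

\begin{document}
\title[Generators of cyclotomic class groups]{Eisenstein deformations and generators of cyclotomic class groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study ordinary deformations of the mod $p$ Galois representation $\chi\oplus 1$, where $\chi$ is an odd Dirichlet character, without assuming that any Selmer group is cyclic. We use them to show that the odd part of the class group of $\Q(\mu_n)$ is generated as a Galois module by $O(\sqrt{n\log n})$ elements. For prime $n$ the bound coming from the class number is roughly linear in $n$. The expected polylogarithmic bound is obtained for the part of the class group supported at the odd primes below $\exp((\log n)^A)$, for any fixed $A$. We deduce a corresponding estimate towards Harbater's conjecture for metabelian extensions of $\Q$.
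\end{abstract}

\maketitle

\section{Introduction}

The tame fundamental group of a curve over a finite field has a number of generators which is linear in the genus and in the degree of the divisor removed. In 1994 Harbater proposed the following analogue over $\Q$ \cite{Harbater}.

\begin{conj}[Harbater]\label{conj}
There is a constant $C$ with the following property. If $M/\Q$ is a finite, tamely ramified Galois extension and $n$ is the product of the primes which ramify in $M$, then $\Gal(M/\Q)$ is generated by at most $\log n+C$ elements.
\end{conj}

Pollak \cite{Pollak} proved the conjecture for groups with a nilpotent subgroup of index at most $3$. It is open for metabelian groups, where the difficulty lies in class groups. For example, if $n$ is prime and $M$ is the Hilbert class field of $\Q(\mu_n)$, it predicts that the class group of $\Q(\mu_n)$ is generated by $\log n+C$ elements as a Galois module. The same question arises in the quantum algorithm of Cramer, Ducas and Wesolowski for short vectors in ideal lattices \cite{CDW}. Their analysis assumes that the relative class group of $\Q(\mu_n)$ is generated by $(\log n)^{O(1)}$ Galois orbits. Schoof's computations \cite{Schoof} support these expectations. However, the only general upper bound known to us comes from the size of the class number, and for prime $n$ it is roughly linear in $n$.

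In this article we lower the exponent of $n$ from $1$ to $1/2$ for the odd part of the class group. Let $L$ be an abelian field of conductor $n$ whose Galois group has exponent $m$. We prove (Theorem \ref{main}) that the odd part of $\Cl_L$ is generated as a Galois module by
\begin{equation}\label{introbound}
O\bigl(\sqrt{m\log n}+(\log n)^2\bigr)
\end{equation}
elements, with an explicit absolute constant. We also prove that $O(\log y+(\log n)^2)$ elements generate the product of its $p$-parts over all odd $p\le y$. Both statements are unconditional, and they cover the plus part as well as the minus part.

We now describe the method. The problem is to bound the multiplicity $r(\chi)$ of a mod $p$ character $\chi$ in the class group. Since Ribet's paper \cite{Ribet} such eigenspaces have been studied through cusp forms congruent to Eisenstein series. Harder and Pink \cite{HP} and Kurihara \cite{Kurihara} related their cyclicity to properties of the Eisenstein Hecke algebra, and Wake and Wang-Erickson \cite{WWE} compared that algebra with a pseudodeformation ring. A bound for $r(\chi)$ which is linear in the number of congruent forms would not improve on the class number. We show that the number of such forms is at least exponential in $r(\chi)$.

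To produce the forms we follow the principle of B\"ockle \cite{Bockle} and Khare--Wintenberger \cite{KW}: a deformation ring which is finite and has few relations must have points in characteristic zero. In the residually reducible case finiteness and modularity are due to Skinner--Wiles \cite{SW} and Pan \cite{Pan}; see Deo \cite{Deo} for an earlier use of these finiteness theorems together with a count of relations. We count relations by Boston's method \cite{Boston}. The obstacle is that when $r(\chi)$ is large, the reducible representations form a large family which can account for all the solutions of the equations.

We therefore pass to the products of the off-diagonal coordinates, which generate the ideal of reducibility of Bella\"iche and Chenevier \cite{BC}. In these coordinates the equations are pulled back from a single determinantal variety. This use of a generic situation is in the spirit of the generalized principal ideal theorem \cite{EE}. The variety is the collapsing of a vector bundle in the sense of Kempf \cite{Kempf}, so its multiplicity can be computed, and it is exponentially large. A theorem of Newton and Thorne \cite{NT} lets us convert multiplicity into a number of distinct eigenforms. The outcome is $r(\chi)=O(\log np)$. The class number gives $r(\chi)=O(m\log n/\log p)$, and the two estimates together give \eqref{introbound}.

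These results fall short of Conjecture \ref{conj} and of the assumption in \cite{CDW} in two ways. First, we say nothing about the $2$-part, since the theorems we quote from \cite{SW,Pan} require $p$ to be odd. Second, the spaces of modular forms which we use grow with $p$. We thus reach a polylogarithmic bound only when $\log p$ is at most a power of $\log n$, and primes of size about $\exp(\sqrt{n\log n})$ are responsible for the square root.

Section \ref{cohomology} collects facts about Galois cohomology, and in section \ref{deformations} we write down equations for the deformations. The determinantal variety is studied in section \ref{variety}, where it is used to define a ring $W$. In section \ref{finiteness} we show that $W$ is finite over the Iwasawa algebra and bound its rank from below. We bound the rank from above in section \ref{components} and draw the consequences for class groups in section \ref{application}.

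\section{Galois cohomology}\label{cohomology}

Let $p$ be an odd prime, $\F$ a sufficiently large finite field of characteristic $p$ and $\Oo$ its ring of Witt vectors. The letter $E$ stands for a finite extension of $\Oo[1/p]$, which we enlarge when necessary. We write $\epsilon$ for the $p$-adic cyclotomic character, $\omega$ for its reduction, and $\tilde\psi$ for the Teichm\"uller lift of a character $\psi$.

Fix decomposition and inertia groups $G_p\supset I_p$ in $G_\Q$, and an element $\gamma$ of the wild inertia group with $\epsilon(\gamma)=1+p$. A character of $G_p$ is tame if and only if it is trivial on $\gamma$. Moreover $\gamma$ topologically generates the Galois group $\Gamma$ of the cyclotomic $\Z_p$-extension of $\Q$.

Let $\chi:G_\Q\to\F^\times$ be a character and $N$ the prime-to-$p$ part of its conductor. Let $K$ be the field cut out by $\chi$ and $\omega$. The group $\Delta=\Gal(K/\Q)$ has order prime to $p$, and we write $\Delta_p$ for its decomposition group at $p$. Let $P$ and $\mG$ be the Galois groups over $K$ and over $\Q$ of the maximal pro-$p$ extension of $K$ unramified outside $p$. Then $\mG\cong P\rtimes\Delta$. The inertia groups of $\mG$ away from $p$ inject into $\Delta$, so the maximal abelian pro-$p$ quotient of $\mG$ is $\Gamma$. For a character $\psi$ of $\Delta$ put
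$$h^i(\psi)=\dim_\F H^i(\mG,\F(\psi)),\qquad r(\psi)=\dim_\F\Hom_\Delta(\Cl_K,\F(\psi)).$$
Since $p\nmid\#\Delta$, the number $r(\psi)$ is also the dimension of the space of everywhere unramified classes in $H^1(G_\Q,\F(\psi))$. In particular it is unchanged if we replace $K$ by the field cut out by $\psi$.

\begin{lemma}\label{dims}
Let $\psi$ be a character of $\Delta$.
\begin{itemize}
\item[(i)] One has $h^1(1)=h^1(\omega)=1$ and $h^2(1)=0$. If $\psi$ is odd, then $h^1(\psi)=h^2(\psi)+1$.
\item[(ii)] If $\psi\ne\omega$, then $H^2(\mG,\F(\psi))\to H^2(G_p,\F(\psi))$ is surjective.
\item[(iii)] One has $r(\psi)\le h^1(\psi)\le r(\psi)+2$ and $r(\psi)\le h^1(\omega\psi^{-1})+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $U$ and $\Cl'$ be the unit group and the class group of $\Oo_K[1/p]$. By \cite[(8.3.11) and (10.4.8)]{NSW} there are exact sequences of $\Delta$-modules
\begin{gather}
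0\to U/p\to H^1(P,\mu_p)\to\Cl'[p]\to0,\label{kummer}\\
0\to\Cl'/p\to H^2(P,\mu_p)\to\bigoplus_{v\mid p}H^2(K_v,\mu_p)\to\F_p\to0.\label{brauer}
\end{gather}
The direct sum is isomorphic to $\F_p[\Delta/\Delta_p]$, and $h^i(\psi)$ is the multiplicity of $\omega\psi^{-1}$ in $H^i(P,\mu_p)$. Let $c\in\Delta$ be complex conjugation. By the unit theorem,
$$[U/p]=[\mu_p]+[\F_p[\Delta/\langle c\rangle]]+[\F_p[\Delta/\Delta_p]]-[\F_p]$$
in the Grothendieck group, and we also have $[\Cl'[p]]=[\Cl'/p]$. Hence $h^1(\psi)-h^2(\psi)=1$ if $\psi$ is trivial or odd. We have $h^1(1)=\dim\Hom(\Gamma,\F)=1$. The trivial character occurs once in $U/p$ and does not occur in $\Cl'[p]$, so $h^1(\omega)=1$. This proves (i). Part (ii) follows from \eqref{brauer} and Shapiro's lemma.

The first two inequalities in (iii) hold because a class in $H^1(\mG,\F(\psi))$ can ramify only at $p$, and $\dim H^1(G_p,\F(\psi))\le2$. The kernel of $\Cl_K\to\Cl'$ is a cyclic $\Delta$-module, so $\psi$ occurs at least $r(\psi)-1$ times in $\Cl'/p$. The last inequality now follows from \eqref{kummer}.
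\end{proof}

\begin{lemma}\label{classnumber}
If $\chi$ has order at most $m$ and conductor dividing $n$, then $p^{r(\chi)}\le(2n)^m$.
\end{lemma}

\begin{proof}
The field cut out by $\chi$ has degree at most $m$ and absolute discriminant $D\le n^m$. Every ideal class contains an integral ideal of norm at most $\sqrt D$. Comparison with the Dedekind zeta function at $2$ shows that there are at most $D\zeta(2)^m$ such ideals. Finally, $r(\chi)$ is at most the $p$-rank of the class group.
\end{proof}

\begin{lemma}\label{iwasawa}
Let $\psi\neq1$ be a character of $\Delta$. For all but finitely many continuous characters $\kappa:\Gamma\to\Z_p^\times$, the restriction map
$$H^1(\mG,E(\tilde\psi\kappa))\to H^1(G_p,E(\tilde\psi\kappa))$$
is injective and its target is one-dimensional.
\end{lemma}

\begin{proof}
The target is one-dimensional unless $\tilde\psi\kappa|_{G_p}$ equals $1$ or $\epsilon$. Let $K_\infty=K(\mu_{p^\infty})$ and let $Y$ be the Galois group of its maximal unramified abelian pro-$p$ extension. Since $\psi\ne1$, a non-zero class restricts to a non-zero equivariant homomorphism on the Galois group of $K_\infty$. If the class is trivial on $G_p$, this homomorphism factors through $Y$. By Iwasawa's theorem $Y\otimes\Q_p$ is finite-dimensional \cite[\S13.3]{Washington}, so only finitely many characters occur in it.
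\end{proof}

\section{Deformations}\label{deformations}

The following assumption is in force until the end of section \ref{components}.

\begin{assumption}\label{ass}
The character $\chi$ is odd, $\chi^2\ne1$, $\chi\ne\omega$, and $h^1(\chi)\ge3$.
\end{assumption}

Put $a=h^1(\chi)$ and $b=h^1(\chi^{-1})\ge1$. We distinguish two cases and define an integer $e$ accordingly:
$$\text{(I)}\quad \chi|_{G_p}\ne1,\quad e=a;\qquad\qquad\text{(II)}\quad\chi|_{G_p}=1,\quad e=a-1.$$

Let $P_p$ be the maximal pro-$p$ quotient of $\ker(G_p\to\Delta_p)$. The map $G_p\to\mG$ factors through $P_p\rtimes\Delta_p$, and by the Schur--Zassenhaus theorem we can choose the two splittings compatibly. As $p\nmid\#\Delta$, there is a minimal presentation $\Phi\to P$ by a free pro-$p$ group on which $\Delta$ acts equivariantly. Choose $\Phi_p\to P_p$ in the same way. The group $\Phi_p\rtimes\Delta_p$ has cohomological $p$-dimension one, so $P_p\to P$ lifts to a $\Delta_p$-equivariant map $\Phi_p\to\Phi$.

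Let $I$ be the augmentation ideal of $\Oo[[\Phi]]$. We say that an element has \emph{type} $\psi$ if $\Delta$ acts on it by $\tilde\psi$. Lifting an eigenbasis of $I/I^2$ to eigenvectors, we identify $\Oo[[\Phi]]$ with a ring of non-commuting power series having $h^1(\psi)$ variables of each type $\psi$. Call the variables of types $1$, $\chi$ and $\chi^{-1}$ respectively $\xi_0$, then $\xi_1,\dots,\xi_a$, then $\eta_1,\dots,\eta_b$. Put
$$A=\Oo[[t_1,t_2,x_1,\dots,x_a,y_1,\dots,y_b]],$$
and regard $x=(x_i)$ and $y=(y_j)$ as column vectors. Following \cite{Boston}, define a continuous homomorphism $\rho=(\rho_{ij}):\Oo[[\Phi\rtimes\Delta]]\to M_2(A)$ by
$$\rho|_\Delta=\bmat\tilde\chi&0\\0&1\emat,\quad \rho(\xi_0)=\bmat t_1&0\\0&t_2\emat,\quad\rho(\xi_i)=\bmat0&x_i\\0&0\emat,\quad\rho(\eta_j)=\bmat0&0\\y_j&0\emat,$$
sending all other variables to zero.

Let $X=(X_{ij})$ be an $a\times b$ matrix of variables. Put $S=\Oo[[t_1,t_2,X]]$ and define $\pi:S\to A$ by $X\mapsto xy^t$. The kernel of $\pi$ is generated by the $2\times2$ minors of $X$, which are the equations of the Segre embedding.

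\begin{lemma}\label{shape}
For every $u\in\Oo[[\Phi\rtimes\Delta]]$ one has
$$\rho(u)\in\bmat\pi(S)&\sum_i\pi(S)x_i\\ \sum_j\pi(S)y_j&\pi(S)\emat.$$
If $u\in pI+I^2$, the same holds with $\pi(\fm_S)$ in place of $\pi(S)$. Each of $t_1$, $t_2$ and $x_iy_j$ has the form $\tr\rho(u)$.
\end{lemma}

\begin{proof}
The displayed matrices form a closed subalgebra which contains the images of $\Delta$ and of the variables. For $u\in I$ the diagonal entries lie in $\pi(\fm_S)$, and the second claim follows by multiplying matrices. For the last claim note that $x_iy_j=\tr\rho(\xi_i\eta_j)$ and that $\rho(\Oo[\Delta])$ contains both diagonal idempotents.
\end{proof}

\begin{prop}\label{equations}
There are matrices $B\in M_{e\times a}(S)$ and $C\in M_{(b-1)\times b}(S)$ with the following properties, where $\fb\subset A$ is the ideal generated by the entries of $\pi(B)x$ and $\pi(C)y$.
\begin{itemize}
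\item[(i)] Modulo $\fm_S$ the matrix $C$ is zero and $B$ has rank at most $2$.
\item[(ii)] The representation $\rho\bmod\fb$ factors through $\mG$.
\item[(iii)] In case \textup{(I)} its restriction to $G_p$ is lower-triangular.
\end{itemize}
\end{prop}

\begin{proof}
Let $R=\ker(\Phi\to P)$ and $J=\ker(\Oo[[\Phi]]\to\Oo[[P]])$, and let $\fn$ be the maximal ideal of $\Oo[[\Phi]]$. The space $\ov R=(R/R^p[R,\Phi])\otimes\F$ is dual to $H^2(P,\F)$, so $\psi$ occurs in it $h^2(\psi)$ times. The map $g\mapsto g-1$ induces an equivariant surjection $\ov R\to J/(\fn J+J\fn)$.

By Lemma \ref{dims}(i) we can choose $g_1,\dots,g_{a-1}\in R$ whose $\chi$-components form a basis of the $\chi$-part of $\ov R$. Choose $g_1',\dots,g_{b-1}'\in R$ similarly for $\chi^{-1}$. The trivial character does not occur in $\ov R$. By Nakayama's lemma the closed two-sided ideal $J$ is generated by the $\chi$-components of the $g_i-1$, the $\chi^{-1}$-components of the $g_j'-1$, and elements of types other than $1,\chi,\chi^{-1}$. By equivariance $\rho$ kills the last of these, while the images of the others have $\rho_{12}(g_i)$, respectively $\rho_{21}(g_j')$, as their only possibly non-zero entry. Thus $\rho$ factors through $\mG$ modulo the elements
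$$\rho_{12}(g_1),\dots,\rho_{12}(g_{a-1}),\qquad\rho_{21}(g_1'),\dots,\rho_{21}(g_{b-1}').$$
The presentation is minimal, so $g-1\in pI+I^2$ for $g\in R$. By Lemma \ref{shape} the displayed elements are linear forms in $x$, respectively $y$, with coefficients in $\pi(\fm_S)$. Lifts of these coefficients to $\fm_S$ define $C$, and in case (II) they also define $B$.

Suppose we are in case (I), and put $h=\dim H^2(G_p,\F(\chi))\in\{0,1\}$. By the local Euler characteristic formula $\Oo[[\Phi_p]]$ has $1+h$ variables of type $\chi|_{\Delta_p}$. Add to our list the upper right entries of their images under $\rho$. The images of the other variables are lower-triangular by equivariance. So modulo the new elements $\rho$ is lower-triangular on $\Phi_p\rtimes\Delta_p$. If $h=0$, we now have $a$ linear forms in $x$, and we take them as the rows of $B$.

If $h=1$, then $H^2(\mG,\F(\chi))\to H^2(P_p,\F(\chi))$ is non-zero by Lemma \ref{dims}(ii). Dually, some element of $\ker(\Phi_p\to P_p)$ maps to an element of $R$ with non-zero $\chi$-component in $\ov R$. We take this element to be $g_1$. Then $\rho_{12}(g_1)$ lies in the ideal generated by the two new elements and may be discarded, so again $a$ linear forms remain. In either situation all but at most two rows of $B$ vanish modulo $\fm_S$.
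\end{proof}

Choose $\varphi\in\ker(G_p\to\Delta_p)$ such that $\gamma$ and $\varphi$ generate the maximal pro-$p$ quotient of $G_p$; a suitable prime-to-$p$ power of a Frobenius element will do. We use the same letters for lifts to $\Phi$ of the images of $\gamma$ and $\varphi$ in $P$. By Lemma \ref{shape} we can choose $T,F_1\in\fm_S$, and in case (II) also $F_2\in\fm_S$, such that $\pi(T)=\det\rho(\gamma)-1$ and
\begin{align*}
\text{(I)}\quad&\pi(F_1)=\rho_{11}(\gamma)-1;\\
\text{(II)}\quad&\pi(F_1)=\det(\rho(\gamma)-1),\qquad\pi(F_2)=\det\bigl(\rho(\gamma)\rho(\varphi)-\rho(\varphi)\rho(\gamma)\bigr).
\end{align*}
In both cases there are $1+a-e$ elements $F_i$. Note that in case (II) the image of $G_p$ under $\rho\bmod\fb$ is a pro-$p$ group, so it is topologically generated by $\rho(\gamma)$ and $\rho(\varphi)$.

\section{A determinantal variety}\label{variety}

Consider the affine space over $\Oo$ of triples $(X,\mathbf B,\mathbf C)$ of matrices of sizes $a\times b$, $e\times a$ and $(b-1)\times b$. Let $\mE$ be the vector bundle on $\PP^{a-1}\times\PP^{b-1}$ whose fibre over a pair of lines $(\ell,\ell')$ is
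$$\{(X,\mathbf B,\mathbf C)\mid X\in\ell\otimes\ell',\ \mathbf B\ell=0,\ \mathbf C\ell'=0\}.$$
The map from $\mE$ to the affine space is proper. Let $Z$ be its image with the reduced structure. Then $Z$ is integral and flat over $\Oo$, and $\mE\to Z$ is an isomorphism over the locus $X\ne0$. The reduced special fibre $Z_\F$ is the birational image of $\mE_\F$, and its dimension is
$$d=ea+(b-1)b+a-e.$$

\begin{prop}\label{multiplicity}
Let $B_0\in M_{e\times a}(\F)$ have rank $c<a$. Then $(0,B_0,0)$ is a point of $Z_\F$ of multiplicity at least $2^{a-c-1}$.
\end{prop}

\begin{proof}
The point lies on $Z_\F$ because $B_0$ has a kernel. After a change of bases we may assume that $B_0$ has the identity as its upper left $c\times c$ block and zeros elsewhere. Write $\mathbf B$ in blocks accordingly, and restrict to the open set where $\mathbf B_{11}$ is invertible. A vector $(v_1,v_2)$ lies in the kernel of $\mathbf B$ if and only if
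$$v_1=-\mathbf B_{11}^{-1}\mathbf B_{12}v_2\quad\text{and}\quad(\mathbf B_{22}-\mathbf B_{21}\mathbf B_{11}^{-1}\mathbf B_{12})v_2=0.$$
So this open subset of $Z_\F$ is the product of a smooth variety, with coordinates $\mathbf B_{11},\mathbf B_{12},\mathbf B_{21}$, and the variety defined in the same way from $(a-c,b,e-c)$. It is therefore enough to treat the case $c=0$, for arbitrary $a,b\ge1$ and $e\ge a-1$.

In that case the point is the vertex of the cone $Z_\F$, and the multiplicity is the degree of $\PP(Z_\F)$. Since $\PP(\mE_\F)\to\PP(Z_\F)$ is birational, this is the degree of the top Segre class of $\mE_\F$ \cite[\S\S3.1--3.2]{Fulton}. Let $u$ and $v$ be the hyperplane classes on the two factors. The bundle $\mE_\F$ is the direct sum of $\Oo(-1,-1)$, of $e$ copies of $\ker(\Oo^a\to\Oo(1,0))$ and of $b-1$ copies of $\ker(\Oo^b\to\Oo(0,1))$. The degree is thus the coefficient of $u^{a-1}v^{b-1}$ in
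$$\frac{(1+u)^e(1+v)^{b-1}}{1-u-v}.$$
All three factors have non-negative coefficients. Keeping only the terms in which $v^{b-1}$ comes from $(1+v)^{b-1}$, we obtain the lower bound $\sum_{i=0}^{a-1}\binom ei\ge2^{a-1}$.
\end{proof}

Let $\mR$ be the completed local ring of $Z\times\mathbf A^2$ at the $\F$-point given by $X=0$, $\mathbf B=B\bmod\fm_S$, $\mathbf C=0$ and $t_1=t_2=0$. It is an $S$-algebra, it is flat over $\Oo$, and it has dimension $d+3$.

\begin{definition}\label{defW}
Let $W$ be the quotient of $\mR$ by the entries of $\mathbf B-B$, the entries of $\mathbf C-C$, and the elements $F_i$. These are $d+1$ elements in all. We regard $W$ as an algebra over $\Lambda=\Oo[[T]]$.
\end{definition}

The map $S\to W$ is surjective. The $2\times2$ minors of $X$ vanish on $Z$, so this map factors through $\pi(S)$. In the same way we find that in $W$
\begin{equation}\label{relations}
BX=0,\qquad CX^t=0,\qquad\text{and in case (I)}\quad\det B=0.
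\end{equation}

\begin{lemma}\label{points}
Let $A'$ be one of the rings $\F'[[s]]$ with $\F'/\F$ finite, $E$, or $E[\delta]/(\delta^2)$. Let $w:W\to A'$ be a continuous $\Oo$-algebra map, and in the last case assume that $w(X)\not\equiv0\bmod\delta$. After a finite extension of $\F'[[s]]$ or $E$, there is a continuous map $A/\fb\to A'$ which agrees with $w$ on $S$. The trace of the resulting representation $\rho_w:\mG\to\GL_2(A')$ determines $w$, and $\det\rho_w=\tilde\chi\kappa$, where $\kappa$ is the character of $\Gamma$ with $\kappa(\gamma)=1+w(T)$.
\end{lemma}

\begin{proof}
If $w(X)=0$, take $x=y=0$. Otherwise choose an entry $w(X_{ij})$ of minimal valuation (modulo $\delta$ in the last case) and a square root $z$ of it. Let $x$ be $z^{-1}$ times the $j$th column of $w(X)$, and let $y^t$ be $z^{-1}$ times the $i$th row. Their entries are topologically nilpotent. We have $xy^t=w(X)$ because the minors vanish, and $w(B)x=0$, $w(C)y=0$ by \eqref{relations}. This defines the map. The trace determines $w$ by Lemma \ref{shape}. The character $\tilde\chi^{-1}\det\rho_w$ is trivial on $\Delta$, so it factors through $\Gamma$.
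\end{proof}

\section{Finiteness over the Iwasawa algebra}\label{finiteness}

We use the following form of the results of Skinner--Wiles and Pan. All representations of $G_\Q$ in it are continuous and unramified outside a finite set of primes.

\begin{thm}[{\cite{SW}; \cite[Theorems 5.1.2 and 6.1.2]{Pan}}]\label{SWP}
Let $p$ be odd.
\begin{itemize}
\item[(i)] Let $\sigma:G_\Q\to\GL_2(\F'[[s]])$ satisfy $\tr\sigma\equiv1+\chi\bmod s$ and $\det\sigma=\chi$, with $\chi$ odd. Suppose that $\sigma|_{G_p}$ is triangular in some basis, with tame diagonal characters. Then $\tr\sigma$ takes values in $\F'$.
\item[(ii)] Let $\sigma:G_\Q\to\GL_2(E)$ be odd, irreducible and residually reducible. Suppose that $\sigma|_{G_p}$ has an unramified quotient of rank one, whose kernel has inertial character $\epsilon^{k-1}$ times a character of finite order, with $k\ge2$. Then $\sigma$ is the representation attached to a newform of weight $k$.
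\end{itemize}
\end{thm}

Pan proves that the universal ordinary pseudodeformation ring of $1+\chi$ with determinant $\tilde\chi$ is finite over $\Oo[[1+p\Z_p]]$, which acts through one of the two local characters. Theorem 5.1.2 of \cite{Pan} treats case (I) and Theorem 6.1.2 treats case (II). In the situation of (i), the map from that ring to $\F'[[s]]$ kills the maximal ideal of $\Oo[[1+p\Z_p]]$. Its image is therefore finite, which gives the statement above.

\begin{prop}\label{lower}
The ring $W$ is finite over $\Lambda$, and $\rank_\Lambda W\ge2^{a-3}$.
\end{prop}

\begin{proof}
Suppose that $W/(p,T)$ is not Artinian. Normalizing a one-dimensional quotient domain, we obtain a local map $w:W/(p,T)\to\F'[[s]]$ which is non-zero on the maximal ideal. By Lemma \ref{points} we have $\det\rho_w=\chi$.

In case (I) the representation $\rho_w|_{G_p}$ is triangular by Proposition \ref{equations}. In case (II) it becomes triangular after a finite extension, since $w(F_2)=0$ and two $2\times2$ matrices with singular additive commutator have a common eigenvector. In both cases $w(F_1)=w(T)=0$ shows that the two diagonal characters are trivial on $\gamma$, hence tame. By Theorem \ref{SWP}(i) and Lemma \ref{shape} the elements $w(t_1)$, $w(t_2)$ and $w(X_{ij})$ lie in $\F'$, so they are zero. This is a contradiction. Hence $W/(p,T)$ is Artinian and $W$ is finite over $\Lambda$.

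Let $\Lambda'=\Lambda[[u_1,\dots,u_{d+1}]]$ act on $\mR$ by sending the $u_i$ to the elements in Definition \ref{defW}. We have just shown that $\mR$ is finite over $\Lambda'$, and both rings have dimension $d+3$. By semicontinuity of fibre dimension and by the flatness of $\mR$ over $\Oo$,
$$\rank_\Lambda W\ \ge\ \rank_{\Lambda'}\mR\ =\ \rank_{\Lambda'/p}\mR/p.$$
The last rank is the multiplicity of $\mR/p$ with respect to the parameter ideal $(T,u_1,\dots,u_{d+1})$ \cite[Theorem 14.8]{Matsumura}. It is at least the multiplicity with respect to the maximal ideal. The completed local ring of $Z_\F\times\mathbf A^2$ is a quotient of $\mR/p$ of the same dimension. So the claim follows from Propositions \ref{equations}(i) and \ref{multiplicity}.
\end{proof}

\section{The reducible and the irreducible components}\label{components}

Let $Q$ be the fraction field of $\Lambda$. Then $W\otimes_\Lambda Q=\prod W_\fq$, where $\fq$ runs over the primes of $W$ with $\fq\cap\Lambda=0$. We call $\fq$ \emph{reducible} if it contains all the $X_{ij}$, and \emph{irreducible} otherwise.

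For a quotient $W'$ of $W$ and a character $\kappa:\Gamma\to\Z_p^\times$ put
$$W'_\kappa=W'[1/p]/(1+T-\kappa(\gamma)).$$
This is a finite-dimensional $\Oo[1/p]$-algebra, and its dimension is at least $\rank_\Lambda W'$. If it has no non-zero tangent vectors, then its dimension is the number of its $\ov\Q_p$-points. We use this remark for each of the two kinds of primes.

\subsection{The reducible components}

\begin{prop}\label{reducible}
One has $\sum_{\fq\ \mathrm{reducible}}\dim_QW_\fq\le2$.
\end{prop}

\begin{proof}
Let $W^0$ be the image of $W$ in the product of these $W_\fq$. Choose $\kappa\ne1$ such that the conclusion of Lemma \ref{iwasawa} holds for all four characters $\tilde\chi^{\pm1}\kappa^{\pm1}$. Let $w$ be a point of $W^0_\kappa$. Then $w(X)=0$ and $\rho_w=\diag(\tilde\chi\kappa_1,\kappa_2)$, where $\kappa_1,\kappa_2$ are characters of $\Gamma$ with product $\kappa$. Since $w(F_1)=0$, one of them is trivial. So there are at most two such points, and it remains to show that neither has a non-zero tangent vector.

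Put $\theta=\tilde\chi\kappa_1/\kappa_2$. Let $x_0\in\ker w(B)$, scaled so that its entries have positive valuation. The substitution $(t,x,y)\mapsto(w(t),x_0,0)$ kills $\fb$ and gives an upper-triangular representation of $\mG$. The associated cocycle with values in $E(\theta)$ depends linearly on $x_0$ by Lemma \ref{shape}. It vanishes on $\Delta$, and it is non-zero if $x_0\ne0$. As $\chi\ne1$, a coboundary which vanishes on $\Delta$ is zero. Using Lemma \ref{iwasawa}, and arguing in the same way for $C$, we obtain injections
\begin{equation}\label{injections}
\ker w(B)\hookrightarrow H^1(G_p,E(\theta)),\qquad\ker w(C)\hookrightarrow H^1(G_p,E(\theta^{-1})).
\end{equation}
In case (I) the first map is zero by Proposition \ref{equations}(iii), whereas $\det w(B)=0$ by \eqref{relations}. So in that case there is no such point $w$.

In case (II) both kernels are non-zero, because $B$ and $C$ have more columns than rows. By \eqref{injections} they are lines, spanned by vectors $x_0$ and $y_0$ which we scale as before. Let $w':W^0_\kappa\to E[\delta]/(\delta^2)$ lift $w$. By \eqref{relations} we have $w'(X)=\delta\lambda x_0y_0^t$ for some $\lambda\in E$. We may therefore compute $w'(F_2)$ by the substitution $(t,x,y)\mapsto(w'(t),\delta\lambda x_0,y_0)$ in $A$. It gives
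$$\rho(\gamma)\rho(\varphi)-\rho(\varphi)\rho(\gamma)=\bmat *\delta&\lambda u\delta\\ v+*\delta&*\delta\emat.$$
Here $u$ and $v$ are the off-diagonal entries of the same commutator in the triangular representations attached to $x_0$ and to $y_0$.

In those representations $\gamma$ has the distinct eigenvalues $1$ and $\kappa(\gamma)$. If $u$ or $v$ were zero, the corresponding representation would be diagonalizable on $G_p$, contrary to \eqref{injections}. Hence $0=w'(F_2)=-\lambda uv\delta$ forces $\lambda=0$. Thus $w'$ corresponds to a diagonal representation $\diag(\tilde\chi\kappa_1',\kappa_2')$, where
$$\kappa_1'(\gamma)\kappa_2'(\gamma)=\kappa(\gamma),\qquad(\kappa_1'(\gamma)-1)(\kappa_2'(\gamma)-1)=0.$$
One of the last two factors is a unit. So $\kappa_i'=\kappa_i$ for $i=1,2$, and $w'$ is the zero tangent vector.
\end{proof}

\subsection{The irreducible components}

We need two facts about newforms. We write $\rho_f$ for the $p$-adic representation of a newform $f$ of weight $k$, normalized so that $\epsilon^{1-k}\det\rho_f$ has finite order.

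\begin{thm}[{\cite[Theorem B]{NT}}]\label{adjoint}
If $f$ is a newform of weight at least $2$ without complex multiplication, then the Bloch--Kato Selmer group $H^1_f(\Q,\ad^0\rho_f)$ is zero.
\end{thm}

\begin{lemma}\label{hida}
Let $k>2$. There are at most $(Np)^2$ newforms $f$ of weight $k$ such that $\rho_f$ has prime-to-$p$ conductor $N$ and, for some integer $i$,
\begin{equation}\label{ordinary}
\rho_f|_{I_p}\cong\bmat\epsilon^{k-1}\tilde\omega^{-i}&*\\0&1\emat.
\end{equation}
\end{lemma}

\begin{proof}
By local-global compatibility \cite{Carayol,Saito}, such a form has level $N$ or $Np$ and $a_p(f)$ is a $p$-adic unit. After $p$-stabilization these forms are linearly independent ordinary forms on $\Gamma_1(Np)$. By the Eichler--Shimura isomorphism their number is at most the dimension of the ordinary part of $H^1(\Gamma_1(Np),\Sym^{k-2}\F_p^2)$. By Hida's argument \cite[\S7.2]{Hida} this space is isomorphic to the ordinary part of $H^1(\Gamma_1(Np),\F_p)$: the coefficient module has the quotient $\F_p$, and $U_p$ kills the cohomology of the kernel. Finally, $\Gamma_1(Np)$ has index less than $(Np)^2$ in the two-generator group $\SL_2(\Z)$, so it is generated by at most $(Np)^2$ elements.
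\end{proof}

\begin{prop}\label{irreducible}
One has $\sum_{\fq\ \mathrm{irreducible}}\dim_QW_\fq\le2(Np)^2$.
\end{prop}

\begin{proof}
In case (II) the equation $F_2=0$ does not specify which eigenline of $\rho(\gamma)$ is stable under $G_p$, and we first separate the two possibilities. Put
\begin{align*}
M_+&=(\rho(\gamma)-\det\rho(\gamma))\,\rho(\varphi)\,(\rho(\gamma)-1),\\
M_-&=(\rho(\gamma)-1)\,\rho(\varphi)\,(\rho(\gamma)-\det\rho(\gamma)).
\end{align*}
Let $\fa_\pm\subset W$ be the ideal generated by the images of the elements $\tr(\rho(u)M_\pm)\in\pi(S)$, for $u\in\Oo[[\Phi\rtimes\Delta]]$.

Let $\fq$ be irreducible, say $X_{ij}\notin\fq$. The conjugate of $\rho$ by $\diag(y_j,1)$ has entries in $\pi(S)[1/x_iy_j]$, so it specializes to a representation over $W_\fq$. Its image spans $M_2(W_\fq)$, since it contains the diagonal idempotents and the images of $\xi_i$ and $\eta_j$. In the local ring $W_\fq$ the element $T$ is a unit and $F_1=0$. So there is a basis in which
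$$\rho(\gamma)=\bmat1+T&0\\0&1\emat,\qquad\rho(\varphi)=\bmat*&\beta_-\\ \beta_+&*\emat.$$
The only possibly non-zero entry of $M_\pm$ is then $-T^2\beta_\pm$, and hence $\fa_\pm W_\fq=(\beta_\pm)$. Also $0=F_2=T^2\beta_+\beta_-$, so $\beta_+W_\fq$ is a cyclic module over $W_\fq/(\beta_-)$. Therefore
\begin{equation}\label{split}
\dim_QW_\fq\le\dim_Q(W/\fa_+)_\fq+\dim_Q(W/\fa_-)_\fq.
\end{equation}
In case (I) we put $\fa_+=0$ and $\fa_-=W$, so that \eqref{split} still holds.

Let $W^\pm$ be the image of $W$ in the product of the rings $(W/\fa_\pm)_\fq$ over all irreducible $\fq$. It suffices to show that $\rank_\Lambda W^\pm\le(Np)^2$. The quotient of $W^\pm$ by the $X_{ij}$ is a torsion $\Lambda$-module. We can thus choose $k>2$ with $k\equiv1\bmod(p-1)$ such that, for $\kappa=\epsilon^{\pm(k-1)}$, every point of $W^\pm_\kappa$ has $X\ne0$.

Let $w$ be a point or a tangent vector of $W^\pm_\kappa$, and write $\chi|_{I_p}=\omega^i$, with $i=0$ in case (II). The image of $\rho_w$ spans the full matrix algebra, so in case (II) the matrix $M_\pm$ specializes to zero. For the plus sign, $\rho_w|_{G_p}$ has a quotient character which is trivial on $\gamma$. In case (I) this is the upper left entry, and in case (II) it is the quotient by the $\kappa(\gamma)$-eigenline of $\gamma$. For the minus sign, the line fixed by $\gamma$ is stable under $G_p$. Put
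$$\sigma_w=\rho_w\otimes\tilde\omega^{-i}\quad\text{for the plus sign},\qquad\sigma_w=\rho_w\otimes\epsilon^{k-1}\quad\text{for the minus sign}.$$
The restriction of a tame character to $I_p$ is determined by its reduction. It follows that $\sigma_w$ has the shape \eqref{ordinary}, with the line stable under $G_p$.

Suppose first that $w$ is a point. Then $\sigma_w$ is odd and irreducible. At a prime other than $p$ inertia acts through a conjugate of $\tilde\chi\oplus1$, so the prime-to-$p$ conductor is $N$. By Theorem \ref{SWP}(ii) we have $\sigma_w\cong\rho_f$ for a newform $f$ of weight $k$. By Lemma \ref{points} the form $f$ determines $w$. Lemma \ref{hida} now shows that $W_\kappa^\pm$ has at most $(Np)^2$ points. Moreover $f$ does not have complex multiplication: since $\chi^2\ne1$, the representation $\chi\oplus1$ is not isomorphic to a non-trivial quadratic twist of itself.

Now let $w$ be a tangent vector at the point corresponding to $f$. Then $\sigma_w$ has constant determinant and defines a class in $H^1(\Q,\ad^0\rho_f)$. Away from $p$ inertia acts through a finite group, so the class is unramified there. Over $\Q_p(\mu_p)$ the representation $\sigma_w$ is an extension of an unramified representation by the $(k-1)$st Tate twist of an unramified representation. Since $k-1\ge2$, every such extension is crystalline, by \cite[Corollary 3.8.4]{BK} and the local Euler characteristic formula. The Bloch--Kato condition can be checked after a finite extension, so the class lies in $H^1_f(\Q,\ad^0\rho_f)$. It is zero by Theorem \ref{adjoint}. Hence $\tr\rho_w$ is constant, and $w$ is the zero tangent vector. We conclude that $\rank_\Lambda W^\pm\le\dim W^\pm_\kappa\le(Np)^2$.
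\end{proof}

\section{Application to class groups}\label{application}

We now drop Assumption \ref{ass}.

\begin{prop}\label{rank}
Let $p$ be an odd prime, and let $\chi:G_\Q\to\ov\F_p^\times$ be a character whose conductor has prime-to-$p$ part $N$. Then $r(\chi)\le2\log_2(Np)+6$.
\end{prop}

\begin{proof}
One of $\chi$ and $\omega\chi^{-1}$ is odd, and the two give the same $K$ and $N$. By Lemma \ref{dims}(iii) it therefore suffices to show that $h^1(\chi)\le2\log_2(Np)+5$ for odd $\chi$. This is clear if $h^1(\chi)\le2$, which includes $\chi=\omega$. If $\chi^2=1$, then Lemmas \ref{dims}(iii) and \ref{classnumber} give $h^1(\chi)\le2\log_2(2Np)+2$. In the remaining case Assumption \ref{ass} holds, and Propositions \ref{lower}, \ref{reducible} and \ref{irreducible} give
\[2^{h^1(\chi)-3}\le\rank_\Lambda W\le2(Np)^2+2\le4(Np)^2.\qedhere\]
\end{proof}

\begin{cor}\label{uniform}
If $\chi$ has order at most $m$ and conductor dividing $n$, then for every odd $p$
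$$r(\chi)\le\sqrt{2m\log_2(2n)}+2\log_2n+6.$$
\end{cor}

\begin{proof}
Put $r=r(\chi)$ and $r_0=2\log_2n+6$, and suppose that $r>r_0$. By Proposition \ref{rank} we have $r-r_0\le2\log_2p$. By Lemma \ref{classnumber} we have $r\log_2p\le m\log_2(2n)$. Hence $(r-r_0)^2\le r(r-r_0)\le2m\log_2(2n)$.
\end{proof}

The following is our main result.

\begin{thm}\label{main}
Let $L$ be a subfield of $\Q(\mu_n)$. Let $m$ be the exponent of $G=\Gal(L/\Q)$, and let $\nu$ be the number of primes dividing $n$. Let $M/L$ be a finite abelian extension of odd degree which is Galois over $\Q$ and unramified at the primes not dividing $n$.
\begin{itemize}
\item[(i)] The $\Z[G]$-module $\Gal(M/L)$ is generated by at most
$$\sqrt{2m\log_2(2n)}+2\log_2n+\nu^2+2\nu+6$$
elements.
\item[(ii)] If all prime factors of $[M:L]$ are at most $y$, where $y\ge1$, then it is generated by at most $2\log_2(ny)+\nu^2+2\nu+6$ elements.
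\end{itemize}
\end{thm}

\begin{proof}
Put $V=\Gal(M/L)$. By Nakayama's lemma and the Chinese remainder theorem, the minimal number of generators of $V$ is the maximum of
$$\dim_\F\Hom_G(V,\F(\chi))$$
over the primes $p\mid\#V$ and the characters $\chi:G\to\F^\times$ in characteristic $p$. Let $G_n$ be the Galois group of the maximal extension of $\Q$ unramified outside $n$ and infinity. By the inflation-restriction sequence for $G_n\to G$, the displayed dimension is at most
$$\dim H^1(G_n,\F(\chi))+\dim H^2(G,\F(\chi)).$$
Each local group $H^1(\Q_v,\F(\chi))$ has dimension at most $2$, so the first term is at most $r(\chi)+2\nu$. Since $G$ is abelian, the second term vanishes unless $\chi=1$. In that case it equals $s(s+1)/2$, where $s$ is the $p$-rank of $G$. As $p$ is odd we have $s\le\nu$, so this term is at most $\nu^2$. Now (i) follows from Corollary \ref{uniform}, and (ii) follows from Proposition \ref{rank}.
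\end{proof}

\begin{cor}\label{cyclotomic}
Let $n\ge3$. The odd part of the class group of $\Q(\mu_n)$ is generated as a Galois module by $O(\sqrt{n\log n})$ elements. For $A\ge2$, the product of its $p$-parts over the odd primes $p\le\exp((\log n)^A)$ is generated by $O((\log n)^A)$ elements. The implied constants are absolute.
\end{cor}

\begin{proof}
Apply Theorem \ref{main} to the corresponding subfields of the Hilbert class field, using $m\le n$ and $\nu\le\log_2n$.
\end{proof}

\begin{cor}\label{metabelian}
Let $M/\Q$ be a non-trivial finite, tamely ramified Galois extension, and let $n$ be the product of the primes which ramify in it. Suppose that the commutator subgroup of $\Gal(M/\Q)$ is abelian of odd order. Then $\Gal(M/\Q)$ is generated by $O(\sqrt{n\log n})$ elements.
\end{cor}

\begin{proof}
The maximal abelian subfield $L$ of $M$ is tamely ramified, so it lies in $\Q(\mu_n)$. Hence $G=\Gal(L/\Q)$ is generated by $\nu$ elements. Lifts of these, together with generators of the $\Z[G]$-module $\Gal(M/L)$, generate $\Gal(M/\Q)$. The claim now follows from Theorem \ref{main}(i).
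\end{proof}

\end{document}
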